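\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\bf A discrete uniformization theorem in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the discrete uniformization theorems of Gu-Luo-Sun-Wu and Gu-Guo-Luo-Sun-Wu from surfaces to arbitrary closed triangulated manifolds of any dimension, for the solid angle curvature of Cooper and Rivin. Flips do not suffice in higher dimensions. We replace them by a canonical convex hull in a singular Minkowski cone, which allows simplices to bend and reduces to Delaunay flipping on surfaces. We prove that every discrete conformal class contains a metric of constant combinatorial curvature, and that the combinatorial Yamabe flow converges to such a metric from any initial value. More generally, the solid angles can be prescribed up to one common factor. In hyperbolic background geometry, the solid angles determine the metric, and we characterize their possible values. As a result, Delaunay polyhedral metrics are globally rigid in all dimensions. We also prove a rigidity theorem for Xu's discrete conformal structures on manifolds with boundary of any dimension.
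\end{abstract}

\section{Introduction}

A discrete conformal structure deforms the edge lengths of a triangulated manifold by one parameter at each vertex. The central problem is to prescribe the curvature at the vertices by such a deformation. For Luo's vertex scaling \cite{L} on closed surfaces, this problem has a complete solution. Bobenko-Pinkall-Springborn \cite{BPS} proved global rigidity. Gu-Luo-Sun-Wu \cite{GLSW} and Gu-Guo-Luo-Sun-Wu \cite{GGLSW} proved existence, uniqueness and convergence of the combinatorial Yamabe flow, once the triangulation is kept Delaunay by flips. See \cite{LLRZ} for noncompact surfaces. On surfaces with boundary, Xu \cite{X2} introduced a class of discrete conformal structures and proved that they are determined by the boundary lengths.

Much less is known in dimension $n\geq 3$. Cooper-Rivin \cite{CR} defined the curvature at a vertex by the volume of its link, which is also the quantity measured by a cone angle or a boundary length on a surface. This curvature has been studied mainly for sphere packings on a fixed triangulation of a $3$-manifold. There rigidity is known \cite{CR,X1,XZ}, and curvature flows converge under additional hypotheses \cite{G1,GJS}. For vertex scaling, variational formulas for Regge's curvature were studied in \cite{G2,CGY}. Pinkall-Springborn \cite{PS} defined discrete conformal equivalence for different triangulations in all dimensions, and observed a basic obstruction to extending the theory of surfaces: most faces of codimension two can never be flipped away. In this paper, we overcome this obstruction and solve the prescribed curvature problem in all dimensions, with no assumption on the topology, the triangulation or the initial metric.

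Suppose $n\geq2$ and $(M,\T)$ is a connected space obtained from finitely many $n$-simplices by gluing their facets in pairs affinely, no face being identified with itself by a nontrivial map. Closed triangulated manifolds are examples. So are ideally triangulated manifolds with boundary, with each boundary component collapsed to a vertex. Let $V$ and $E$ be the sets of vertices and edges. A corner of a simplex is denoted by the same letter as its vertex.

A \textbf{Euclidean polyhedral metric} is a function $l:E\to\R_{>0}$ that makes each simplex a nondegenerate Euclidean simplex. If $\Omega_i$ is the sum of the solid angles at $i\in V$, the \textbf{combinatorial curvature} at $i$ is
$$K_i=\operatorname{Vol}(\mathbb S^{n-1})-\Omega_i.$$
The metric is \textbf{Delaunay} if, for each facet, the signed distances to it from the two adjacent circumcenters have nonnegative sum. A distance is positive when the circumcenter lies on the side of its own simplex. The vertex scaling of $l$ by $u\in\R^V$ is $(u*l)_{ij}=e^{(u_i+u_j)/2}l_{ij}$.

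Fix a Euclidean polyhedral metric $l$. For each simplex $\sigma$, take a vector space with one basis vector $e_i$ for each corner, and set
\begin{equation}\label{gram}
\ip{e_i}{e_i}=0,\qquad \ip{e_i}{e_j}=-\tfrac12 l_{ij}^2 .
\end{equation}
This form has signature $(n,1)$. Let $C_\sigma$ be the cone of nonnegative combinations of the $e_i$, and write $|x|=\sqrt{-\ip xx}$ on it. The cones $C_\sigma$ glue to a space $C$. The ideal hyperbolic simplices $\{|x|=1\}$ glue to a space $X\subset C$, which has one cusp for each vertex and has cone angles along the faces of codimension two. Following \cite{BPS,GLSW,PS}, two polyhedral metrics, possibly on different triangulations, are \textbf{discrete conformal} if their spaces $X$ are isometric, preserving the labels of the cusps. For a hyperbolic polyhedral metric $l'$, the words Delaunay and discrete conformal refer to the Euclidean metric $2\sinh(l'/2)$.

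We write $C^\circ$, $X^\circ$ and so on for the complement of the faces of codimension at least two. Two cones with a common facet can be placed on opposite sides of it in $\R^{n,1}$, so $C^\circ$ is a flat Lorentzian manifold.

\begin{definition}\label{def}
A function $F:C\to\R$ is \textbf{concave} if it is continuous, positively homogeneous of degree one, and concave near each point of $C^\circ$. For a discrete conformal factor $u\in\R^V$, set $w_i=e^{-u_i}$ and
$$F_w=\inf\{F\mid F\text{ is concave and }F(e_i)\geq w_i\text{ for all }i\in V\}.$$
The hypersurface $S_u=\{F_w=1\}$ is identified with $M$ by radial projection. Let $g_u$ be its induced metric. Let $h_u$ be the metric on $S_u$ induced by the map
$$x\mapsto (x,1)/\sqrt{1+|x|^2}\in C\times\R,$$
where $(x,r)$ has squared norm $\ip xx-r^2$. We call $u$ \textbf{Delaunay} if $F_w$ is linear on the cone over each simplex of some ideal triangulation of $X$.
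\end{definition}

We will see that $g_u$ and $h_u$ are measurable Riemannian metrics, uniformly equivalent to $l$, for every $u$. The Delaunay factors give exactly the Euclidean and hyperbolic Delaunay metrics in the class $X$. In particular, $g_u=u*l$ whenever $u*l$ is Delaunay. For $n=2$, every $u$ is Delaunay, and $\{g_u\}$, $\{h_u\}$ are the discrete conformal classes of \cite{GLSW,GGLSW}. Let $\Omega_i(u)$ and $\Omega^h_i(u)$ be the solid angles of $g_u$ and $h_u$ at $i$, that is, the volumes of the sets of unit vectors in their tangent cones. Our main results are the following.

\begin{theorem}\label{main}
Suppose $l$ is a Euclidean polyhedral metric on $(M,\T)$ and $b\in\R_{>0}^V$.
\begin{description}
\item[(a)] There is exactly one number $\lambda=\lambda(b)$ for which the equation $\Omega(u)=\lambda b$ has a solution. It is given by
\begin{equation}\label{minmax}
\lambda(b)=\max_{u}\min_i\frac{\Omega_i(u)}{b_i}=\min_u\max_i\frac{\Omega_i(u)}{b_i}.
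\end{equation}
\item[(b)] The solution is unique up to adding a constant if one solution is Delaunay, or if all cone angles of $X$ are at most $2\pi$.
\item[(c)] For any $X$, the set of solutions is contractible, and for almost every $b$ the solution is unique up to adding a constant.
\end{description}
\end{theorem}

\begin{theorem}\label{hyp}
The map $\Omega^h$ is a homeomorphism from $\R^V$ onto $\{b\in\R^V_{>0}\mid\lambda(b)>1\}$.
\end{theorem}

The number $\mathcal Y=\operatorname{Vol}(\mathbb S^{n-1})-\lambda(1,\dots,1)$ is a discrete conformal invariant, which plays the role of the Yamabe constant. The following statements are special cases of the two theorems.

\begin{corollary}\label{cor}
\begin{description}
\item[(a)] Every discrete conformal class contains a metric $g_u$ with $K_i=\mathcal Y$ for all $i$. It contains a metric $h_u$ with $K_i=0$ for all $i$ if and only if $\mathcal Y<0$, and this $h_u$ is unique.
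\item[(b)] Two discrete conformal Delaunay polyhedral metrics with the same combinatorial curvature are similar in the Euclidean case and isometric in the hyperbolic case.
\end{description}
\end{corollary}

The solutions are found by the combinatorial Yamabe flows
\begin{align}
\frac{du_i}{dt}&=\frac{\Omega_i(u)}{b_i}-\frac1{|V|}\sum_{j\in V}\frac{\Omega_j(u)}{b_j},\label{flowE}\\
\frac{du_i}{dt}&=\Omega^h_i(u)-b_i.\label{flowH}
\end{align}
For $b\equiv1$, the first one is Luo's flow $du_i/dt=K_{av}-K_i$.

\begin{theorem}\label{flows}
For any $b\in\R^V_{>0}$ and any initial value, the solution of (\ref{flowE}) exists for all time and converges to a solution of $\Omega(u)=\lambda(b)b$. The solution of (\ref{flowH}) exists for all time and converges if and only if $\lambda(b)>1$.
\end{theorem}

\begin{remark}
On a surface with $N$ triangles, $\lambda(b)=\pi N/\sum_i b_i$, and Theorems \ref{main} and \ref{hyp} reduce to the uniformization theorems of \cite{GLSW,GGLSW}. For $n\geq3$, the simplices of $g_u$ are convex hypersurfaces in Minkowski space, and they may be bent along faces of codimension two. This cannot be avoided, see Remark \ref{need}. We do not prove that a bent simplex always consists of finitely many flat pieces. As in \cite{CR,G1}, curvature is prescribed at the vertices only, and no claim of constant sectional curvature is made.
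\end{remark}

Our method also applies to manifolds with boundary. Suppose $\T$ is an ideal triangulation, so that $V$ is the set of boundary components. A function $l:E\to\R_{>0}$ is a \textbf{metric with geodesic boundary} if, for each simplex, the matrix with diagonal entries $1$ and off-diagonal entries $-\cosh l_{ij}$ has signature $(n,1)$. Each simplex is then a truncated hyperbolic simplex. Fix such a metric $l^0$ and set $\eta_{ij}=\cosh l^0_{ij}$. The discrete conformal structure of \cite{X2} is
\begin{equation}\label{xu}
\cosh l_{ij}=\frac{\cos\alpha_i\cos\alpha_j+\eta_{ij}}{\sin\alpha_i\sin\alpha_j},\qquad \alpha\in(0,\tfrac\pi2)^V.
\end{equation}
Construct $C$ with $\ip{e_i}{e_i}=1$ and $\ip{e_i}{e_j}=-\eta_{ij}$ in place of (\ref{gram}). We call $\alpha$ Delaunay if (\ref{xu}) is a metric with geodesic boundary and the function which is linear on each $C_\sigma$ and equals $\cos\alpha_i$ at $e_i$ is concave. For constant $\alpha$, this concavity is the condition defining Kojima's canonical decomposition \cite{K}.

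\begin{theorem}\label{bdy}
In every dimension $n\geq2$, a Delaunay factor $\alpha$ is uniquely determined, among Delaunay factors, by the volumes of the boundary components.
\end{theorem}

For $n=2$, this is contained in \cite[Theorem 1.1]{X2}, which needs no Delaunay condition and allows more general weights.

Definition \ref{def} extends the convex hull construction of Epstein-Penner \cite{EP} to singular spaces. The solid angles are not treated as the gradient of an energy. Instead we use a maximum principle, in the spirit of Alexandrov's comparison of polyhedra with vertices on given rays \cite{A} and of Chow-Luo's treatment of circle packings \cite{CL}. Our description of a link by a squared distance function follows the generalized convex polytopes of Bobenko-Izmestiev \cite{BI}.

Section \ref{s2} shows that every discrete conformal factor is admissible. Section \ref{s3} proves the maximum principle for solid angles. Section \ref{s4} proves Theorem \ref{main} (a) and (b). Section \ref{s5} studies the flows and proves Theorems \ref{main} (c), \ref{hyp} and \ref{flows}. Section \ref{s6} proves Theorem \ref{bdy}, and Section \ref{s7} lists some open problems.

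\section{Admissibility of all discrete conformal factors}\label{s2}

\subsection{The concave envelope}

Fix a corner $e=e_i$ of a simplex $\sigma$, and a null vector $f$ with $\ip ef=-1$. Write
\begin{equation}\label{coord}
x=se+tf+y,\quad y\perp e,f,\qquad\text{so that}\qquad t=-\ip xe,\quad |x|^2=2st-|y|^2.
\end{equation}
Here $|y|$ is the Euclidean norm. On $C_\sigma$ we have $s,t\geq0$, and the points $z=y/t$ form a Euclidean $(n-1)$-simplex. The simplices coming from the corners at $i$ glue to a compact connected piecewise Euclidean space $\Sigma_i$. The vector
$$\nu(z)=f+z+\tfrac12|z|^2e$$
is the unique null vector with $t=1$ and $y=z$. There is $s_0>0$ such that $\nu(z)+se\in C$ for all $z\in\Sigma_i$ and $s\geq s_0$.

Fix $\delta>0$ so small that, in each ideal simplex, the horoballs $\{t\leq\delta\}$ at different corners are disjoint and miss the opposite facets. They glue to cusp neighborhoods $U_i\subset X$. On $U_i$, the function $\log t$ has unit gradient, and a level set of $t$ is a copy of $\Sigma_i$ scaled by $t$. In particular, $X$ is complete. Let $L_w$ be the function which is linear on each $C_\sigma$ with $L_w(e_i)=w_i$.

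\begin{lemma}\label{env}
The function $F_w$ is concave, $F_w\geq L_w$, and $F_w(e_i)=w_i$. For fixed $x$, the function $w\mapsto F_w(x)$ is nondecreasing, homogeneous of degree one and convex.
\end{lemma}
\begin{proof}
Set $\Lambda=\max_j w_j/\delta$. On the part of the cone over $U_i$ where $\Lambda t<w_i|x|$, define
\begin{equation}\label{barrier}
B(x)=\frac{w_i|x|^2}{2t}+\frac{\Lambda^2t}{2w_i}=w_i\Big(s-\frac{|y|^2}{2t}\Big)+\frac{\Lambda^2t}{2w_i}.
\end{equation}
On the rest of the cone over $X$, set $B(x)=\Lambda|x|$. Both expressions are locally concave. Their difference is $(w_i|x|-\Lambda t)^2/(2w_it)$, so they match to first order, and $B$ is locally concave on $C^\circ$. Since $y/t$ is bounded, $B$ extends continuously to $C$ with $B(e_i)=w_i$. Thus $B$ is a competitor in Definition \ref{def}.

Each competitor is concave on each $C_\sigma$. Hence $L_w\leq F_w\leq B$ and $F_w(e_i)=w_i$. As an infimum of competitors, $F_w$ is upper semicontinuous, and it is concave on each $C_\sigma$ and on each convex chart of $C^\circ$. A finite concave function on a polyhedral set is lower semicontinuous \cite[Theorem 10.2]{R}, so $F_w$ is continuous. Monotonicity and homogeneity in $w$ are clear. Convexity follows from $F_{w+w'}\leq F_w+F_{w'}$.
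\end{proof}

\begin{lemma}\label{geod}
Suppose $Y$ is $X$, or a space glued from finitely many compact Euclidean or hyperbolic simplices by pairing facets. For each $x\in Y^\circ$ and almost every direction at $x$, the geodesic in this direction extends to all of $\R$ inside $Y^\circ$.
\end{lemma}
\begin{proof}
By completeness, a geodesic that cannot be continued converges to a point $q\notin Y^\circ$. Near $q$ it meets only facets containing $q$, so its development points straight at $q$, and its last piece lies in one simplex. It therefore reaches a face of codimension two through a finite chain of simplices. There are countably many chains, and each one excludes a null set of directions.
\end{proof}

\begin{lemma}\label{grad}
At a point of differentiability in the interior of $C_\sigma$, write $dF_w=-\ip p\cdot$. For fixed $w$, all these vectors $p$ lie in a compact set of future timelike vectors. Moreover, $\log F_w$ is $1$-Lipschitz on $X$.
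\end{lemma}
\begin{proof}
Choose $c>0$ with $L_w\geq c|x|$. Suppose $x\in X$ is a point of differentiability and $\gamma$ is a geodesic as in Lemma \ref{geod}, with $\gamma(0)=x$ and unit tangent vector $\xi$. The cone over $\gamma$ develops onto a convex planar cone, on which $F_w$ is concave. Hence
$$c\leq F_w(\gamma(r))\leq-\ip p{x\cosh r+\xi\sinh r}\qquad\text{for all }r\in\R.$$
By density, $-\ip p\cdot\geq c$ on the whole hyperboloid. Thus $p$ is future timelike and $|p|\geq c$. On $X$ we have $|p|^2=F_w^2-|\nabla F_w|^2$, which gives the last assertion.

It remains to bound $p$. Over a compact part of $X$, this follows from $-\ip px=F_w(x)$. In the region (\ref{barrier}), scale $x$ so that its coefficient of $e=e_i$ in the basis of corners is $1$. Then $x$ is bounded and $x-e\in C_\sigma$. Write $p=s'e+t'f+y'$. Concavity gives $t'=-\ip pe\geq F_w(e)=w_i$, while $t'\leq-\ip px=F_w(x)$ is bounded. Furthermore,
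$$st'+ts'-y\cdot y'=F_w(x)\leq B(x)\leq w_is+\frac{\Lambda^2t}{2w_i}.$$
Since $y/t$ is bounded, this gives $s'\leq c'(1+|y'|)$ for a constant $c'$. As $|y'|^2\leq2s't'$, both $s'$ and $y'$ are bounded.
\end{proof}

Hence $F_w$ is Lipschitz and $S_u$ is uniformly spacelike. The form $\ip\cdot\cdot-dF_w^2$ is positive definite on $\ker dF_w$ and negative on $x$, so it has signature $(n,1)$. It follows that $g_u$ and $h_u$ are Riemannian and uniformly equivalent to $l$.

\subsection{Relationships with Delaunay triangulations}

\begin{proposition}\label{del}
\begin{description}
\item[(a)] The families $\{g_u\}$ and $\{h_u\}$ depend only on $X$, up to a translation of $u$.
\item[(b)] $F_w=L_w$ if and only if $u*l$ is a Delaunay polyhedral metric. In this case $g_u=u*l$, and $h_u$ is the hyperbolic polyhedral metric $l'$ with $2\sinh(l'/2)=u*l$.
\item[(c)] If $X$ is a hyperbolic manifold, for instance if $n=2$, then every $g_u$ is glued from finitely many convex Euclidean polytopes with vertex set $V$.
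\end{description}
\end{proposition}
\begin{proof}
(a) The space $C$ is the cone over $X$ with one ray added for each cusp. A change of $(\T,l)$ rescales the vectors $e_i$ and changes the set $C^\circ$. The latter does not affect concavity. Indeed, a continuous function on a ball which is locally concave outside a polyhedron of codimension two is concave, since generic segments avoid the polyhedron.

(b) The equality $F_w=L_w$ holds exactly when $L_w$ is concave. The simplex $C_\sigma\cap\{L_w=1\}$ has vertices $v_i=e_i/w_i$ and edge lengths $u*l$. It is Euclidean if $F_w=L_w$, by Lemma \ref{grad}. So we may assume that all these simplices are Euclidean, and the rest is the tilt computation of \cite{SW}.

Let $\sigma,\sigma'$ share a facet, with unit normal $N$ pointing into $C_\sigma$. On the two cones, $L_w$ equals $-\ip p\cdot$ and $-\ip{p'}\cdot$, where $p=p_0+aN$, $p'=p_0-a'N$ and $p_0\perp N$. Concavity across the facet means $a+a'\geq0$. The first simplex has circumcenter $p/|p|^2$ and circumradius $1/|p|$, and the facet has circumradius $1/|p_0|$. So the signed distance from the circumcenter to the facet is
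$$\frac{a}{|p_0|\sqrt{|p_0|^2-a^2}}.$$
This is odd and increasing in $a$. Hence $a+a'\geq0$ is the Delaunay condition. Finally, the vertices of $h_u$ are $(v_i,1)$, so $\cosh l'_{ij}=1-\ip{v_i}{v_j}=1+\frac12(u*l)_{ij}^2$.

(c) Write $X=\mathbb H^n/\Gamma$. By \cite{EP}, the convex hull of the $\Gamma$-orbits of the $v_i$ has compact spacelike faces, finite in number modulo $\Gamma$, which project to a tessellation of $\mathbb H^n$. The homogeneous function equal to $1$ on these faces is a competitor. Every competitor is at least $1$ on them by concavity. So they form $S_u$.
\end{proof}

\section{A maximum principle for solid angles}\label{s3}

\subsection{The tangent cone at a vertex}

Let $\mathcal R_i$ be the convex set of positive Lipschitz functions $\rho$ on $\Sigma_i$ such that $\rho-|z|^2$ is locally concave in the Euclidean charts of $\Sigma_i^\circ$. Along a complete unit speed geodesic from a point of differentiability, we have
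$\min\rho\leq\rho(0)+\rho'(0)r+r^2$ for all $r$. By Lemma \ref{geod}, this gives
\begin{equation}\label{H}
\rho-\tfrac14|\nabla\rho|^2\geq\min\rho>0\quad\text{almost everywhere.}
\end{equation}
For $\rho\in\mathcal R_i$, we can therefore define
$$J(\rho)=\int_{\Sigma_i}\LL(\rho,\nabla\rho),\qquad \LL(\rho,q)=\rho^{-n/2}H,\qquad H=\sqrt{\rho-\tfrac14|q|^2}.$$
For $z\in\Sigma_i$, set
\begin{equation}\label{rho}
\rho_i^w(z)=\frac2{w_i}\lim_{s\to\infty}\big(F_w(\nu(z)+se_i)-sw_i\big).
\end{equation}
The expression in brackets is nondecreasing in $s$, because $F_w$ is superadditive on $C_\sigma$. By (\ref{barrier}), it is at most $\Lambda^2/(2w_i)$. So the limit exists.

\begin{lemma}\label{rholem}
The function $\rho^w_i$ belongs to $\mathcal R_i$, and it has the following properties.
\begin{description}
\item[(a)] It is unchanged by scaling $w$, and nondecreasing in $w_j$ for $j\neq i$. The product $w_i\rho_i^w(z)$ is convex in $w$.
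\item[(b)] There is $c_0>0$, independent of $w$, such that
$$c_0\frac{\max_jw_j}{w_i}-2s_0\leq\rho_i^w\leq\Big(\frac{\max_jw_j}{\delta w_i}\Big)^2.$$
\item[(c)] The map $w\mapsto\rho_i^w$ is locally Lipschitz in the supremum norm.
\end{description}
\end{lemma}
\begin{proof}
The function $\rho_i^w$ is Lipschitz because $F_w$ is. The function
$$\rho_i^w(z)-|z|^2=\frac2{w_i}\lim_{s\to\infty}\big(F_w(f+z+se_i)-sw_i\big)$$
is locally a limit of concave functions. At a point of differentiability, $-\ip p{e_i}\geq w_i$ gives
$$F_w(\nu(z)+se_i)-sw_i\geq-\ip p{\nu(z)}.$$
The right side has a positive lower bound by Lemma \ref{grad}. Thus $\rho_i^w\in\mathcal R_i$.

Part (a) follows from Lemma \ref{env}, and the upper bound in (b) was noted above. Since $F_w\geq L_w$, the value of $F_w$ at the barycenter of some ideal simplex is at least a fixed multiple of $\max_jw_j$. As $\log F_w$ is $1$-Lipschitz,
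\begin{equation}\label{harnack}
F_w\geq c_Z\max_jw_j\quad\text{on each compact set }Z\subset X,
\end{equation}
with $c_Z>0$ independent of $w$. Taking $s=s_0$ in (\ref{rho}) gives the lower bound in (b). Finally, a locally uniformly bounded family of convex functions is locally uniformly Lipschitz, which proves (c).
\end{proof}

\begin{lemma}\label{formula}
$\Omega_i(u)=J(\rho_i^w)$ and $\Omega_i^h(u)=J(\rho_i^w+e^{2u_i})$.
\end{lemma}
\begin{proof}
Write $\rho=\rho_i^w$. By (\ref{rho}), the derivative of $F_w$ at $v_i=e_i/w_i$ in the direction $\nu(z)+se_i$ is $w_i(s+\rho(z)/2)$. So the tangent cone of $S_u$ at $v_i$ consists of the rays through
$$\xi(z)=\nu(z)-\tfrac12\rho(z)e_i.$$
We have $\ip\xi\xi=\rho$ and $\ip{d\xi}{d\xi}=|dz|^2$. The unit vectors $\xi/\sqrt\rho$ therefore carry the metric
$$\frac{|dz|^2}\rho-\frac{d\rho^2}{4\rho^2},$$
whose volume element is $\LL(\rho,\nabla\rho)\,dz$. The differential of the map defining $h_u$ sends $\xi$ to $(\xi,0)-(v_i,1)/w_i$. This vector has squared norm $\rho+w_i^{-2}$, and its differential in $z$ is $(d\xi,0)$. The second formula follows in the same way.
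\end{proof}

\subsection{Monotonicity of the solid angle}

The next proposition needs no condition on the cone angles of $\Sigma_i$.

\begin{proposition}\label{mono}
If $\rho_0,\rho_1\in\mathcal R_i$ and $\rho_0\leq\rho_1$, then $J(\rho_0)\geq J(\rho_1)$. Equality holds only if $\rho_0=\rho_1$.
\end{proposition}
\begin{proof}
Set $\kappa=\frac14(\max\rho_1)^{-(n+1)/2}$. For $\rho\in\mathcal R_i$ with $\rho\leq\max\rho_1$ and for Lipschitz $\varphi\geq0$, we claim that
\begin{equation}\label{var}
-\int(\LL_\rho\varphi+\LL_q\cdot\nabla\varphi)\geq\kappa D_\rho(\varphi)\geq0,\qquad
D_\rho(\varphi):=\int\big(2(n-1)\varphi+\nabla\rho\cdot\nabla\varphi\big).
\end{equation}

Suppose first that $\varphi$ has compact support in $\Sigma_i^\circ$ and that $\rho$ is smooth near this support. Put $q=\nabla\rho$ and $A=2I-\nabla^2\rho\geq0$. Then $\nabla H=Aq/(4H)$, and
\begin{align*}
\rho^{n/2}\LL_\rho&=\frac1{2H}-\frac{nH}{2\rho},\\
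-\rho^{n/2}\operatorname{div}\LL_q&=\frac{2(n-1)-\operatorname{tr}A}{4H}-\frac{n|q|^2}{8H\rho}-\frac{A(q,q)}{16H^3}.
\end{align*}
Since $H^2+|q|^2/4=\rho$, the terms without $A$ cancel in the sum. Hence
$$\LL_\rho-\operatorname{div}\LL_q=-\rho^{-n/2}\Big(\frac{\operatorname{tr}A}{4H}+\frac{A(q,q)}{16H^3}\Big)\leq-\kappa\operatorname{tr}A.$$
As $D_\rho(\varphi)=\int\varphi\operatorname{tr}A$, integration by parts gives (\ref{var}).

If $\rho$ is not smooth, mollify it near the support of $\varphi$ with a radial kernel. This preserves the upper bound on $\rho$ and the inequality $A\geq0$. It preserves the lower bound (\ref{H}) by Jensen's inequality. The gradients converge boundedly almost everywhere, so (\ref{var}) passes to the limit.

For general $\varphi$, take a cutoff $\chi_\varepsilon$ which vanishes within distance $\varepsilon$ of the faces of codimension two, equals $1$ beyond distance $2\varepsilon$, and is $\varepsilon^{-1}$-Lipschitz. Then $\int|\nabla\chi_\varepsilon|=O(\varepsilon)$. The functions $\LL_\rho$, $\LL_q$ and $\nabla\rho$ are bounded. Applying (\ref{var}) to $\chi_\varepsilon\varphi$ and letting $\varepsilon\to0$ proves the claim.

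Now take $\varphi=\rho_1-\rho_0$ and integrate (\ref{var}) along $\rho_0+r\varphi$, $0\leq r\leq1$. We get
$$J(\rho_0)-J(\rho_1)\geq\kappa\Big(D_{\rho_0}(\varphi)+\frac12\int|\nabla\varphi|^2\Big)\geq0.$$
In the case of equality, $\varphi$ is constant and $D_{\rho_0}(\varphi)=2(n-1)\varphi\operatorname{Vol}(\Sigma_i)$ vanishes. So $\varphi=0$.
\end{proof}

\begin{corollary}\label{max}
The maps $\Omega$ and $\Omega^h$ are locally Lipschitz, and $0<\Omega_i^h<\Omega_i$. Suppose $u'-u$ attains its maximum $m$ at $i$.
\begin{description}
\item[(a)] $\Omega_i(u')\leq\Omega_i(u)$, with equality only if $\rho_i^{w'}=\rho_i^w$.
\item[(b)] If $m>0$, then $\Omega^h_i(u')<\Omega^h_i(u)$.
\end{description}
\end{corollary}
\begin{proof}
We have $e^mw'\geq w$ with equality at $i$, so $\rho_i^{w'}\geq\rho_i^w$ by Lemma \ref{rholem} (a). All the inequalities follow from Lemma \ref{formula} and Proposition \ref{mono}. If $|\rho'-\rho|\leq\varepsilon\leq\frac12\min\rho$, then $J(\rho+\varepsilon)\leq J(\rho')\leq J(\rho-\varepsilon)$. By (\ref{H}), the outer terms differ by at most $c\varepsilon$, where $c$ depends only on $\Sigma_i$ and on positive upper and lower bounds for $\rho$. The Lipschitz property now follows from Lemma \ref{rholem} (c).
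\end{proof}

\section{Existence and rigidity of discrete conformal structures}\label{s4}

\begin{proof}[\bf Proof of Theorem \ref{main} (a)]
For $R>0$, consider the compact convex set
$$P=\Big\{u\ \Big|\ \sum_k u_k=0,\ u_i-u_j\leq R\text{ for all }i,j\Big\}.$$
Suppose $u\in P$ and $u_i-u_j=R$. Then $u$ is minimal at $j$, so $\Omega_j(u)\geq\Omega_j(0)>0$ by Corollary \ref{max}. On the other hand,
\begin{equation}\label{small}
J(\rho)\leq\operatorname{Vol}(\Sigma_i)(\min\rho)^{-(n-1)/2},
\end{equation}
and $\rho^w_i\geq c_0e^R-2s_0$. So we can fix $R$ such that $\Omega_i(u)/b_i<\Omega_j(u)/b_j$ in this situation.

Let $W(u)$ be the right side of (\ref{flowE}), and let $\pi$ be the nearest point projection to $P$. By Brouwer's theorem, $u\mapsto\pi(u+W(u))$ has a fixed point in $P$. There $W(u)$ is a nonnegative combination of the outer normals $\mathbf 1_i-\mathbf 1_j$ with $u_i-u_j=R$. It has negative inner product with each of them. Hence $W(u)=0$, that is, $\Omega(u)=\lambda b$ for some $\lambda>0$.

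For any $u'$, apply Corollary \ref{max} (a) at a maximum and at a minimum of $u'-u$. This gives
$$\min_i\frac{\Omega_i(u')}{b_i}\leq\lambda\leq\max_i\frac{\Omega_i(u')}{b_i},$$
which proves (\ref{minmax}) and the uniqueness of $\lambda$.
\end{proof}

For the rigidity, we need one more family of concave functions.

\begin{lemma}\label{dist}
Suppose all cone angles of $X$ are at most $2\pi$, and $o\in X$. Then
$$G_o(x)=|x|\cosh d(o,x/|x|)$$
extends to a concave function on $C$. The numbers $\tau_k=G_o(e_k)$ are positive, and $\tau_k\to\infty$ as $o$ goes out any cusp other than $k$. For each $k$, there is $z\in\Sigma_k$ such that
$$G_o(\nu(z)+se_k)=\tau_ks+\frac1{2\tau_k}\quad\text{for all large }s.$$
\end{lemma}
\begin{proof}
Each facet of $X$ has exactly two sides, and the links of the faces of codimension at least two are connected. A complete piecewise hyperbolic space with these properties and with cone angles at most $2\pi$ has curvature at least $-1$ in the sense of Alexandrov \cite{BGP,AKP}. By Toponogov's comparison theorem, $\phi=\cosh d(o,\cdot)$ satisfies $\phi''\leq\phi$ along geodesics. This says exactly that $G_o$ is locally concave on $C^\circ$.

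Choose a horoball $\{t\leq\delta'\}\subset U_k$ not containing $o$. Let $D$ be its distance from $o$, and put $\tau_k=\delta'e^D$. In this horoball,
$$\log(\tau_k/t)\leq d(o,x)\leq\log(\tau_k/t)+t\operatorname{diam}\Sigma_k.$$
The first inequality is an equality on the vertical ray from a point nearest to $o$. Thus $G_o(x)=(1+o(1))\,\tau_k|x|^2/(2t)$ as $x\to e_k$, and $G_o$ extends continuously with $G_o(e_k)=\tau_k$. Let $z$ correspond to that vertical ray. For $x=\nu(z)+se_k$, we have $|x|=\sqrt{2s}$ and $d(o,x/|x|)=\log(\tau_k\sqrt{2s})$, which gives the formula. Finally, $D\to\infty$ as $o$ goes out another cusp.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main} (b)]
Suppose $u,u'$ are two solutions. Add a constant to $u'$ so that $w'\geq w$ and $I=\{i\mid w'_i=w_i\}$ is nonempty. By Corollary \ref{max} (a),
\begin{equation}\label{same}
\rho_i^{w'}=\rho_i^w\quad\text{for all }i\in I.
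\end{equation}
Assume that $I\neq V$.

First suppose $u$ is Delaunay. By Proposition \ref{del} (a), we may assume $F_w=L_w$. Take an edge $ij$ with $i\in I$ and $j\notin I$. At the corresponding vertex $z$ of $\Sigma_i$, we have $\nu(z)=2e_j/l_{ij}^2$. Since $F_{w'}\geq L_{w'}$,
$$\rho_i^{w'}(z)\geq\frac{4w_j'}{w_il_{ij}^2}>\frac{4w_j}{w_il_{ij}^2}=\rho_i^w(z).$$
This contradicts (\ref{same}).

Now suppose the cone angles are at most $2\pi$. For $r>0$, let $w(r)$ equal $w$ on $I$ and $rw$ outside $I$. Fix $r_1>1$ with $w(r_1)\leq w'$. For $i\in I$, the function $r\mapsto\rho_i^{w(r)}(z)$ is convex and nondecreasing by Lemma \ref{rholem}. By (\ref{same}), it is constant on $[1,r_1]$. Hence
\begin{equation}\label{const}
\rho_i^{w(r)}=\rho_i^w\quad\text{for all }i\in I\text{ and }0<r\leq r_1.
\end{equation}
Choose $o$ so far out a cusp not in $I$ that $\tau_k^{-2}<\min\rho_k^w$ for all $k\in I$. Let $i\in I$ maximize $w_i/\tau_i$ over $I$, and set $G=(w_i/\tau_i)G_o$. For small $r$, the function $G$ is a competitor for $w(r)$, and $G(e_i)=w_i$. So $F_{w(r)}\leq G$. At the point $z$ of Lemma \ref{dist}, this gives
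$$\rho_i^{w(r)}(z)\leq\tau_i^{-2}<\min\rho_i^w,$$
contradicting (\ref{const}).
\end{proof}

\begin{remark}\label{need}
Flips alone cannot give Theorem \ref{main} (a). Suppose $n=3$, an edge $ij$ of $X$ has cone angle different from $2\pi$, and there is a vertex other than $i,j$. This edge belongs to every ideal triangulation of $X$. Put $w_i=w_j=\varepsilon$ and $w_k=1$ otherwise. By (\ref{harnack}), $F_w(e_i+e_j)>2\varepsilon$ for small $\varepsilon$, so $u$ is not Delaunay. By Theorem \ref{main} (b), no Delaunay polyhedral metric in the class has solid angles proportional to $b=\Omega(u)$.
\end{remark}

\section{Combinatorial Yamabe flows}\label{s5}

\begin{lemma}\label{ode}
Suppose $\Phi:\R^V\to\R^V$ is locally Lipschitz and has a zero. Suppose also that $\Phi_i(u')\leq\Phi_i(u)$ whenever $u'-u$ is maximal at $i$. Then every solution of $du/dt=\Phi(u)$ exists for all time and converges to a zero of $\Phi$. The limit is a $1$-Lipschitz function of the initial value in the supremum norm.
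\end{lemma}
\begin{proof}
For two solutions, the hypothesis shows that $\max_i(u'_i-u_i)$ is nonincreasing. Hence so is $\|u'-u\|_\infty$. Comparison with a zero of $\Phi$ shows that each solution is bounded and exists for all time. Comparing $u(t+h)$ with $u(t)$ and letting $h\to0$, we see that $\max_i\Phi_i(u(t))$ is nonincreasing. Call its limit $\mu$.

Let $\tilde u(t)$ be the solution starting at a limit point of $u(t)$, and put $v=\Phi(\tilde u)$. By continuous dependence, $\max_iv_i(t)=\mu$ for all $t\geq0$. In particular, $\tilde u(t+h)\leq\tilde u(t)+h\mu$. Let $\hat u$ be $\tilde u(t+h)$ with its $i$-th entry raised to $\tilde u_i(t)+h\mu$. Then $\hat u-\tilde u(t)$ is maximal at $i$, so $\Phi_i(\hat u)\leq v_i(t)$. For $0<h\leq1$, it follows that
$$v_i(t+h)\leq v_i(t)+c\int_t^{t+h}(\mu-v_i),$$
where $c$ is a Lipschitz constant of $\Phi$ on a large ball. So $e^{ct}(\mu-v_i(t))$ is nondecreasing. The nonempty sets $\{i\mid v_i(t)=\mu\}$ therefore shrink as $t$ grows, and some $i$ belongs to all of them. Since $\tilde u_i$ is bounded, $\mu=0$.

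The same argument for the minimum gives $\Phi(\tilde u(0))=0$. Now $\|u(t)-\tilde u(0)\|_\infty$ is nonincreasing and tends to zero along a sequence. So it tends to zero.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{flows} for (\ref{flowE}) and of Theorem \ref{main} (c)]
By Corollary \ref{max} and Theorem \ref{main} (a), Lemma \ref{ode} applies to $\Phi_i=\Omega_i/b_i-\lambda(b)$. A solution of (\ref{flowE}) is obtained from a solution of $du/dt=\Phi(u)$ by adding the constant that keeps $\sum_iu_i$ fixed. So it converges to a zero of $\Phi$.

The limit map in Lemma \ref{ode} retracts $\R^V$ onto the set of solutions, which is therefore contractible. Consider the map $u\mapsto\Omega(u)/\sum_i\Omega_i(u)$ on the hyperplane $\sum_iu_i=0$. It is a locally Lipschitz map between manifolds of dimension $|V|-1$. By the area formula, almost every fiber is at most countable. Each fiber is nonempty and connected, so almost every fiber is a point.
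\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{hyp} and of Theorem \ref{flows} for (\ref{flowH})]
If $u\neq u'$, then $u'-u$ or $u-u'$ has a positive maximum. So $\Omega^h$ is injective by Corollary \ref{max} (b). If $\Omega^h(u)=b$, then $\Omega_i(u)>b_i$ for all $i$, and $\lambda(b)>1$ by (\ref{minmax}). In particular, this holds if (\ref{flowH}) converges.

Conversely, suppose $\lambda(b)>1$ and $\Omega(u^*)=\lambda(b)b$. Fix an initial value $u^0$. By Lemma \ref{formula} and (\ref{small}), for a large constant $r$ we have, in every coordinate,
$$u^*-r\leq u^0\leq u^*+r,\qquad\Omega^h(u^*-r)>b>\Omega^h(u^*+r).$$
By Corollary \ref{max} (b), the flow (\ref{flowH}) preserves the coordinatewise order. Hence the solution from $u^*-r$ is nondecreasing, the solution from $u^*+r$ is nonincreasing, and the solution from $u^0$ stays between them. The two monotone solutions converge to solutions of $\Omega^h=b$, which coincide by injectivity. This proves existence and convergence. Finally, $\Omega^h$ is a homeomorphism onto its image by invariance of domain.
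\end{proof}

\section{Rigidity on manifolds with boundary}\label{s6}

In this section $\ip{e_i}{e_i}=1$, $\ip{e_i}{e_j}=-\eta_{ij}<-1$ and $w_i=\cos\alpha_i$. At a corner $i$, the vectors $y_j=e_j+\eta_{ij}e_i$ are timelike and orthogonal to $e_i$. They span the cone over a boundary simplex of $l^0$. These simplices glue to the boundary component $Y_i$ of $l^0$. On the cone over $Y_i$, set $\psi^\alpha=L_w/\sin\alpha_i$, so that
\begin{equation}\label{psi}
\psi^\alpha(y_j)=\frac{\cos\alpha_j+\eta_{ij}\cos\alpha_i}{\sin\alpha_i}>0.
\end{equation}

\begin{lemma}\label{bvol}
If (\ref{xu}) is a metric with geodesic boundary, then its $i$-th boundary component has volume $\tilde J(\psi^\alpha)$, where
$$\tilde J(\psi)=\int_{Y_i}\frac{\sqrt{1+\psi^2-|\nabla\psi|^2}}{(1+\psi^2)^{n/2}}.$$
\end{lemma}
\begin{proof}
For the form $Q=\ip\cdot\cdot-L_w^2$, the vectors $e_j/\sin\alpha_j$ have the Gram matrix of the metric (\ref{xu}). The $Q$-orthogonal projection along $e_i$ maps the cone spanned by the $y_j$ onto the cone over the new boundary simplex. It pulls $Q$ back to
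$$Q(y,y)-\frac{Q(y,e_i)^2}{\sin^2\alpha_i}=\ip yy-\psi^\alpha(y)^2.$$
On $e_i^\perp$, subtracting $\psi^2$ from the form multiplies its determinant by $1+\psi^2-|\nabla\psi|^2$. It also rescales the unit hyperboloid radially by $(1+\psi^2)^{-1/2}$. The volume of a region in the hyperboloid is $n$ times the volume of its cone to the origin, and the formula follows.
\end{proof}

\begin{lemma}\label{bmono}
Suppose $\psi_0,\psi_1$ are concave functions on the cone over $Y_i$, linear on each simplicial cone, and $0<\psi_0<\psi_1$ on $Y_i$. Then $\tilde J(\psi_0)>\tilde J(\psi_1)$.
\end{lemma}
\begin{proof}
Put $\varphi=\psi_1-\psi_0$ and $\psi=\psi_0+r\varphi$, $0\leq r\leq1$. The first paragraph of the proof of Lemma \ref{grad} gives $|\nabla\psi|\leq\psi$. Write the integrand as $\LL=HT^{-n/2}$, where $T=1+\psi^2$, $q=\nabla\psi$ and $H=\sqrt{T-|q|^2}\geq1$. In each simplex, $H$ is constant and $\Delta\psi=(n-1)\psi$. So
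$$\LL_\psi-\operatorname{div}\LL_q=\frac{n\psi}{HT^{n/2+1}}\,(T-H^2-|q|^2)=0.$$
Let $a,a'$ be the outward normal derivatives of $\psi$ from the two sides of a facet of $Y_i$, and let $q_0$ be its gradient along the facet. Integration by parts gives
$$\frac d{dr}\tilde J(\psi)=-\sum_{\text{facets}}\int\varphi\, T^{-n/2}\big(\beta(a)+\beta(a')\big),\qquad\beta(a)=\frac a{\sqrt{T-|q_0|^2-a^2}}.$$
Concavity gives $a+a'\geq0$, and $\sum\int(a+a')=(n-1)\int_{Y_i}\psi>0$. Since $\beta$ is odd and strictly increasing, the derivative is negative.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{bdy}]
Suppose $\alpha\neq\alpha'$ are Delaunay, and put $d=\alpha'-\alpha$. After exchanging the two factors if necessary, there is $i$ with $d_i=\|d\|_\infty>0$. Along the segment from $\alpha$ to $\alpha'$, the derivative of (\ref{psi}) is
$$-\frac{d_i(\eta_{ij}+\cos\alpha_i\cos\alpha_j)+d_j\sin\alpha_i\sin\alpha_j}{\sin^2\alpha_i}\leq-\frac{d_i\big(\eta_{ij}+\cos(\alpha_i+\alpha_j)\big)}{\sin^2\alpha_i}<0.$$
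So $\psi^{\alpha'}<\psi^\alpha$ on $Y_i$. Both functions are concave, being positive multiples of restrictions of concave functions. By Lemmas \ref{bvol} and \ref{bmono}, the $i$-th boundary volume is strictly larger for $\alpha'$ than for $\alpha$.
\end{proof}

\section{Open problems}\label{s7}

\subsection{The structure of the convex hull}

By Proposition \ref{del}, the metric $g_u$ is polyhedral when $u$ is Delaunay or $X$ is nonsingular. In general, the hull may acquire new vertices on the singular faces.

\begin{question}
Is $F_w$ piecewise linear with finitely many pieces when all cone angles of $X$ are at most $2\pi$? When some cone angles exceed $2\pi$, can the solution in Theorem \ref{main} fail to be unique up to a constant?
\end{question}

\subsection{Prescribing other curvatures}

Theorem \ref{bdy} gives rigidity only, and our maximum principle is specific to the volumes of links.

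\begin{question}
Which boundary volumes are attained when the construction of Definition \ref{def} is applied to the structure (\ref{xu}) for $n\geq3$? Is there an analogue of Theorem \ref{main} for the Regge scalar curvature of \cite{G2}?
\end{question}

\begin{thebibliography}{99}
\bibitem{AKP} S. Alexander, V. Kapovitch, A. Petrunin, \emph{Alexandrov geometry: foundations}, Grad. Stud. Math. 236, Amer. Math. Soc., 2024.
\bibitem{A} A. D. Alexandrov, \emph{Convex polyhedra}, Springer, 2005.
\bibitem{BI} A. Bobenko, I. Izmestiev, \emph{Alexandrov's theorem, weighted Delaunay triangulations, and mixed volumes}, Ann. Inst. Fourier 58 (2008).
\bibitem{BPS} A. Bobenko, U. Pinkall, B. Springborn, \emph{Discrete conformal maps and ideal hyperbolic polyhedra}, Geom. Topol. 19 (2015).
\bibitem{BGP} Yu. Burago, M. Gromov, G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992).
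\bibitem{CGY} D. Champion, D. Glickenstein, A. Young, \emph{Regge's Einstein-Hilbert functional on the double tetrahedron}, Differential Geom. Appl. 29 (2011).
\bibitem{CL} B. Chow, F. Luo, \emph{Combinatorial Ricci flows on surfaces}, J. Differential Geom. 63 (2003).
\bibitem{CR} D. Cooper, I. Rivin, \emph{Combinatorial scalar curvature and rigidity of ball packings}, Math. Res. Lett. 3 (1996).
\bibitem{EP} D. B. A. Epstein, R. C. Penner, \emph{Euclidean decompositions of noncompact hyperbolic manifolds}, J. Differential Geom. 27 (1988).
\bibitem{GJS} H. Ge, W. Jiang, L. Shen, \emph{On the deformation of ball packings}, Adv. Math. 398 (2022).
\bibitem{G1} D. Glickenstein, \emph{A combinatorial Yamabe flow in three dimensions}, Topology 44 (2005).
\bibitem{G2} D. Glickenstein, \emph{Discrete conformal variations and scalar curvature on piecewise flat two and three dimensional manifolds}, J. Differential Geom. 87 (2011).
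\bibitem{GGLSW} X. Gu, R. Guo, F. Luo, J. Sun, T. Wu, \emph{A discrete uniformization theorem for polyhedral surfaces II}, J. Differential Geom. 109 (2018).
\bibitem{GLSW} X. Gu, F. Luo, J. Sun, T. Wu, \emph{A discrete uniformization theorem for polyhedral surfaces}, J. Differential Geom. 109 (2018).
\bibitem{K} S. Kojima, \emph{Polyhedral decomposition of hyperbolic 3-manifolds with totally geodesic boundary}, Adv. Stud. Pure Math. 20 (1992).
\bibitem{L} F. Luo, \emph{Combinatorial Yamabe flow on surfaces}, Commun. Contemp. Math. 6 (2004).
\bibitem{LLRZ} F. Luo, Y. Luo, Z. Rao, X. Zhao, \emph{Discrete uniformization of polyhedral surfaces}, arXiv:2608.22491.
\bibitem{PS} U. Pinkall, B. Springborn, \emph{A discrete version of Liouville's theorem on conformal maps}, arXiv:1911.00966.
\bibitem{R} R. T. Rockafellar, \emph{Convex analysis}, Princeton Univ. Press, 1970.
\bibitem{SW} M. Sakuma, J. Weeks, \emph{The generalized tilt formula}, Geom. Dedicata 55 (1995).
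\bibitem{X1} X. Xu, \emph{On the global rigidity of sphere packings on 3-dimensional manifolds}, J. Differential Geom. 115 (2020).
\bibitem{X2} X. Xu, \emph{A new class of discrete conformal structures on surfaces with boundary}, arXiv:2110.08474.
\bibitem{XZ} X. Xu, C. Zheng, \emph{Rigidity and deformation of generalized sphere packings on 3-dimensional manifolds with boundary}, arXiv:2309.01205.
\end{thebibliography}

\end{document}
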